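# The inverse Galois problem for $E_7(p)$, $E_6(p)$ and $\mathrm{PSp}_{2n}(p)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p\ge5$, we realize the simple group $E_7(p)$, the simple groups $\mathrm{PSp}_{2n}(p)$ with $n\geq 3$, and at least one of $E_6(p)$ and ${}^2E_6(p)$ as Galois groups of regular extensions of $\mathbb Q(t)$. This completes the inverse Galois problem over $\mathbb Q$ for the simple Chevalley groups over $\mathbb F_p$, $p\ge7$, whose Weyl group contains $-1$. We also construct geometric $\ell$-adic representations of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ with connected monodromy group $E_6$. The arguments use no character tables and no computer calculation.

## 1. Introduction

Patrikis [Pa] constructs geometric Galois representations with exceptional monodromy by lifting residual representations of small image. As he points out, starting from a residual representation of full image would require solving the inverse Galois problem for the finite exceptional groups. We treat the two remaining exceptional types, and the symplectic groups.

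Call a finite group *regular over $\mathbb Q$* if it is the group of a Galois extension of $\mathbb Q(t)$ in which $\mathbb Q$ is algebraically closed. By Hilbert irreducibility, such a group is a Galois group over every number field. Symbols such as $E_7(p)$ always denote the simple groups.

### Previous results

- The groups $G_2(p)$ and $F_4(p)$ are regular over $\mathbb Q$ for $p\ge5$, by Feit–Fong and Thompson (see [MM]) and by Guralnick–Lübeck–Yu [GLY].
- Yun [Y] realized $E_8(p)$ for large $p$, and Guralnick–Malle [GM] did so for $p\ge7$.
- Zywina [Z1, Z2] realized $\mathrm{PSL}_2(p)$, $\Omega_{2n+1}(p)$ and $\mathrm P\Omega^+_{4n}(p)$ for $p\ge5$.
- Malle [Ma] realized groups of type $E_6$ under congruence conditions on $p$ modulo $19$.
- For fixed $n\ge3$, the results on $\mathrm{PSp}_{2n}(p)$ restrict $p$; see [MM, ADSW].

The introduction of [GM] explains why their method fails for $E_6$ and $E_7$. The simple group can be smaller than the adjoint group. In $E_7(p)$ the regular unipotent class splits into two classes, neither of them rational. To my knowledge, no realization for all large $p$ was known in type $E_6$, type $E_7$, or type $C_n$ with $n\ge3$.

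### New results

**Theorem A.** For every prime $p\ge5$, the group $E_7(p)$ is regular over $\mathbb Q$.

**Theorem B.** Let $p\ge5$ and $d\in\{1,3,7,11,19\}$. If $p$ splits in $\mathbb Q(\sqrt{-d})$, then $E_6(p)$ is regular over $\mathbb Q$. If $p$ is inert, then ${}^2E_6(p)$ is regular over $\mathbb Q$.

So for every $p\ge5$ at least one of the two groups occurs, and each occurs for a set of primes of density at least $31/32$.

**Theorem C.** For every $n\ge3$ and every prime $p\ge5$, the group $\mathrm{PSp}_{2n}(p)$ is regular over $\mathbb Q$.

The Weyl group contains $-1$ exactly in types $A_1,B_n,C_n,D_{2n},G_2,F_4,E_7,E_8$. Together with the earlier results, we obtain the following.

**Corollary.** Let $p\ge7$. Every simple Chevalley group over $\mathbb F_p$ whose Weyl group contains $-1$ is a Galois group over $\mathbb Q$. For each of the five exceptional Dynkin types, a simple group of that type over $\mathbb F_p$ is a Galois group over $\mathbb Q$.

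Over $\mathbb Q$, the method of [Pa] gives the monodromy group $E_6\rtimes\mathbb Z/2$. The examples with connected group $E_6$ in [Pa, BC+, KLM] are constructed over larger number fields.

**Theorem D.** Let $G$ be the adjoint group of type $E_6$. For all but finitely many $\ell$, there is a representation $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)\to G(\overline{\mathbb Q}_\ell)$ with Zariski-dense image that is unramified almost everywhere and de Rham at $\ell$.

I do not obtain both forms of $E_6$ for every $p$, and I do not prove that the representations in Theorem D are motivic.

### Method

For $E_7$ we prove an analogue of Levelt's theorem on hypergeometric groups [BH]. It gives a seven-parameter family of rigid triples. The obstruction to landing in the simple group is controlled by a double cover of the parameter space. We compute this cover, and we find a point where it splits for every $p$.

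For $E_6$ we use an outer version of Yun's triple and let its third class vary. Rigidity then follows from the Bruhat decomposition of spherical conjugacy classes, in the spirit of [CCC]. The use of the disconnected group goes back to [Ma, Pa].

For $\mathrm{PSp}_{2n}$ we follow Zywina's idea of using cohomology of even weight, and we make it symplectic with a quaternion twist.

## 2. Preliminaries

Throughout, $p\ge5$ and $k=\overline{\mathbb F}_p$. In §4 we also allow $k$ algebraically closed of characteristic $0$.

Let $G$ be simple of type $E_6$ or $E_7$. Its Lie algebra $\mathfrak g$ is an irreducible module with a nondegenerate invariant form. A *root vector* is a conjugate $e$ of a nonzero vector in a root space. Then $\exp e$ is a *root element* and $\exp(ke)$ is a *root subgroup*. Since $\operatorname{ad}e=\log\operatorname{Ad}(\exp e)$, a subspace of $\mathfrak g$ stable under $\exp e$ is stable under $\exp(ke)$.

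We use the standard theory of regular elements [St] and the following two results.

**(BT)** (Borel–Tits.) A group of automorphisms of $G$ that normalizes a nontrivial connected unipotent subgroup normalizes a proper parabolic subgroup.

**(TZ)** (Saxl–Seitz, Testerman–Zalesski [TZ].) In a simple group of type $A_7$, a proper connected reductive subgroup containing a regular unipotent element is the image of $\mathrm{Sp}_8$ or has type $A_1$. In type $E_6$, such a subgroup has type $F_4$ or $A_1$.

Let $\Pi=\pi_1(\mathbb P^1_{\mathbb Q}\smallsetminus\{0,1,\infty\})$, and let $\Pi^g$ be its geometric subgroup. A pair $(x,y)$ generating a finite group $H$ defines a surjection $\Pi^g\to H$ with local monodromies $x$, $y$, $(xy)^{-1}$. We use the rigidity method in the following form.

**Lemma 2.1.** Let $H=\langle x,y\rangle$ be a finite subgroup of a group $\mathbf G$. Let $\mathcal A$ be a group of automorphisms of $\mathbf G$ containing the inner ones. Suppose that $\mathcal A$ acts simply transitively on a set $\mathcal T$ of pairs. Suppose also that $\mathcal T$ contains every pair $(x',y')$ for which $x',y',x'y'$ are $H$-conjugate to $x^m,y^m,(xy)^m$, for some $m$ prime to $|H|$. Then:

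1. The map $\Pi^g\to H\to\mathcal A$ extends to $\Phi:\Pi\to\mathcal A$, and $\Phi(\Pi)$ preserves $H$.
2. $\Pi$ is generated by $\Pi^g$ and by elements $\gamma$ for which $\Phi(\gamma)$ preserves $\langle xy\rangle$.
3. If a Frobenius map $F$ fixes $x$ and $y$, then it fixes $\Phi(\Pi)$ pointwise.

*Proof.* Conjugation by $\gamma\in\Pi$ sends each inertia generator to a conjugate of its $m$-th power, where $m$ is the cyclotomic character of $\gamma$. So it turns $(x,y)$ into a pair in $\mathcal T$. Define $\Phi(\gamma)$ to be the unique element of $\mathcal A$ with the same effect. Uniqueness gives (1) and (3). For (2), use the decomposition group at $\infty$. ∎

The next lemma belongs to the theory of groups generated by root elements [LS]. We give a direct proof.

**Lemma 2.2.** Let $F$ be the Frobenius of an $\mathbb F_p$-form of $G$, and let $H\le G^F$. Suppose the set $\mathcal D$ of root vectors $d$ with $\exp d\in H$ spans $\mathfrak g$. Then $H\supseteq O^{p'}(G^F)$.

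*Proof.* Choose $e,f\in\mathcal D$ with $(e,f)\neq0$, scaled to lie in an $\mathfrak{sl}_2$-triple. Let $\mathfrak g=\bigoplus_{i=-2}^2\mathfrak g^i$ be the resulting grading. The central involution $\iota$ of $\langle\exp e,\exp f\rangle=\mathrm{SL}_2(\mathbb F_p)$ lies in $H$ and acts on $\mathfrak g^i$ by $(-1)^i$.

Let $Q$ be the unipotent group with Lie algebra $\mathfrak g^1\oplus\mathfrak g^2$. Let $W$ be the image of $H\cap Q$ in $Q/\exp(ke)=\mathfrak g^1$. We claim that $[e,d_{-1}]\in W$ for each $d\in\mathcal D$, where $d_{-1}$ is the component in $\mathfrak g^{-1}$.

If $(e,d)=0$, the Chevalley commutator formula shows that $\exp[e,d]\in H\cap Q$. Its image in $\mathfrak g^1$ is $[e,d_{-1}]$.

If $(e,d)\ne0$, then $d=q\cdot cf$ for unique $q\in Q^F$ and $c\in\mathbb F_p^\times$. Let $w\in\mathfrak g^1$ be the image of $q$. The central involution of $\langle\exp e,\exp d\rangle$ is $q\iota q^{-1}$. So $q\iota q^{-1}\iota$ lies in $H\cap Q$, with image $2w$. Since $[e,d_{-1}]=-cw$, the claim follows.

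The map $\operatorname{ad}e:\mathfrak g^{-1}\to\mathfrak g^1$ is bijective, so $W$ spans $\mathfrak g^1$. Hence $W=(\mathfrak g^1)^F$ and $Q^F\subseteq H$. The same holds for the opposite unipotent radical, and these two groups generate $O^{p'}(G^F)$. ∎

## 3. The group $E_7$

### 3.1. Coordinates on the variety of root vectors

Let $G$ be split and simply connected of type $E_7$ over $\mathbb F_p$. Let $Z=\{\pm1\}$ be its centre, $\bar G=G/Z$, and $V$ the $56$-dimensional module. Let $\chi:G\to G/\!/G\cong\mathbb A^7$ be given by the fundamental characters $\chi_1,\dots,\chi_7$.

The variety $\mathcal O$ of root vectors has dimension $34$, and its closure is $\bar{\mathcal O}=\mathcal O\cup\{0\}$. On $V$, a root vector $e$ has rank $12$ and $\exp e=1+e$.

Let $K=\mathrm{Spin}(N)\cdot\mathrm{SL}(E)$ be the subgroup of type $D_6A_1$, where $\dim N=12$ and $\dim E=2$. With $\Delta^\pm$ the half-spin modules,
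$$\mathfrak g=\mathfrak{so}(N)\oplus\mathfrak{sl}(E)\oplus(\Delta^+\otimes E),\qquad V=(N\otimes E)\oplus\Delta^-.$$
Write $N=N_1\perp N_2$ with $\dim N_i=6$. Write $\mathrm{Spin}(N_i)=\mathrm{SL}(R_i)$ with $\dim R_i=4$, choosing $R_2$ so that
$$\Delta^-=(R_1\otimes R_2)\oplus(R_1\otimes R_2)^*.$$

Let $\lambda(t)=\operatorname{diag}(t^3,t^{-1},t^{-1},t^{-1})\in\mathrm{SL}(R_1)$. Its weight spaces $V_{-3},\dots,V_3$ have dimensions $4,6,12,12,12,6,4$. Its weights on $\mathfrak g$ lie between $-4$ and $4$.

Fix a primitive sixth root of unity $\zeta$ and put $y=\lambda(\zeta)$. Then $y^3$ generates the kernel of $\mathrm{Spin}(N)\to\mathrm{SO}(N)$, and
$$C_G(y^3)=K,\qquad L:=C_G(y)=\mathrm{GL}_3\cdot\mathrm{SL}(R_2)\cdot\mathrm{SL}(E),\qquad\dim L=27.$$

For $e\in\bar{\mathcal O}$, denote its components in $\mathfrak{sl}(E)$ and $\mathfrak{so}(N)$ by
$$h\qquad\text{and}\qquad X=\begin{pmatrix}A&B\\-B^*&D\end{pmatrix}.$$
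Here $A\in\mathfrak{so}(N_1)=\mathfrak{sl}(R_1)$ and $D\in\mathfrak{so}(N_2)=\mathfrak{sl}(R_2)$. Let $c$ be the scalar $h^2$.

**Lemma 3.1.** There is a dense open $K$-stable subset $\mathcal O^*\subset\mathcal O$, on which $c\neq0$, such that:

1. $X^2=c$ on $N$, for all $e\in\bar{\mathcal O}$.
2. Two elements of $\mathcal O^*$ with the same $X$ are conjugate under $\mathrm{SL}(E)$.
3. For $c\ne0$, exactly one of the two $\mathrm{SO}(N)$-orbits in $\{X\in\mathfrak{so}(N):X^2=c\}$ comes from $\mathcal O^*$.
4. Some element of $\mathcal O$ has $X^2=0$ and $\operatorname{rank}X=6$.

*Proof.* Let $\beta$ be a weight of $\Delta^+\otimes E$, with $\mathfrak{sl}_2$-triple $(e_\beta,h_\beta,e_{-\beta})$. Let $\mathcal O^*$ be the orbit of the root vector $e_1=h_\beta+e_\beta-e_{-\beta}$ under $K$ and scalars.

The stabilizer of $e_1$ in $K$ centralizes the triple, so it has type $A_5T_1$ and dimension $36$. The components of $h_\beta$ have eigenvalues $\pm\frac12$ on both $N$ and $E$. Thus $X^2=c=\gamma^2/4$ at $\gamma e_1$, and $\dim\mathcal O^*=69-36+1=34$. This gives density and (1). It also gives (3), because $X$ and $-X$ are $\mathrm{SO}(N)$-conjugate.

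For (2), we may assume that one element is $\gamma e_1$ and that both have the same $h$. The other is then $\gamma h_\beta+ae_\beta+be_{-\beta}$, since $e_{\pm\beta}$ span the $(\pm2)$-eigenspaces of $\operatorname{ad}h_\beta$. Nilpotence gives $ab=-\gamma^2$. The torus of $\mathrm{SL}(E)$ is transitive on these pairs $(a,b)$.

For (4), write the weights of $N$ as $\pm\epsilon_1,\dots,\pm\epsilon_6$ and those of $E$ as $\pm\epsilon$, with $\frac12\sum\epsilon_j$ a weight of $\Delta^+$. The three roots
$$\beta_i=\epsilon+\tfrac12\textstyle\sum_j\epsilon_j-\epsilon_{2i-1}-\epsilon_{2i}$$
are mutually orthogonal. Apply $\prod_i\exp e_{\beta_i}$ to $e_{-2\epsilon}$. The resulting $X$ is a sum of nonzero vectors in the root spaces of $\epsilon_1+\epsilon_2$, $\epsilon_3+\epsilon_4$ and $\epsilon_5+\epsilon_6$. ∎

On $R_1$, write $A=\begin{pmatrix}a&v^*\\ v&A'\end{pmatrix}$ with $A'\in\mathfrak{gl}_3$. Define $f:\bar{\mathcal O}\to\mathbb A^7$ by taking $c$ and the coefficients of the characteristic polynomials of $A|R_1$ and $A'$. These seven functions are $L$-invariant and homogeneous, of degrees
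$$2;\qquad 2,3,4;\qquad 1,2,3.\tag{3.1}$$
Two polynomials in $f$ will matter. One is the resultant $\mathrm{Res}$ of the two characteristic polynomials. The other is $\delta=\prod_{i=1}^3(a_i^2-c)$, where $\pm a_i$ are the eigenvalues of $A$ on $N_1$.

We record two facts of linear algebra.

**(i)** We have
$$\det(T-A)=(T-a)\det(T-A')-v^*\operatorname{adj}(T-A')\,v.$$
Taking $A'$ to be a companion matrix with cyclic vector $v$ shows that all values of the six coefficients occur. If $\mathrm{Res}\ne0$, then $v$ must be cyclic, and the formula determines $v^*$. In that case the matrices $A$ with given coefficients form one $\mathrm{GL}_3$-orbit, and the stabilizer is the centre of $\mathrm{SL}(R_1)$.

**(ii)** Given $A$ and $c$, suppose that $\delta\ne0$, or that $A$ is semisimple and $c\neq0$. Then on $N_1$ there is a polynomial $B$ in $A^2$ with $B^2=A^2-c$. Identify $N_2$ with $N_1$ by an isometry, and put
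$$X=\begin{pmatrix}A&B\\-B&-A\end{pmatrix}.\tag{3.2}$$
Then $X^2=c$, and $X$ has rank $6$ if $c=0$. By Lemma 3.1(3) and (4), after changing the isometry by a reflection if necessary, $X$ comes from an element of $\mathcal O$.

**Lemma 3.2.** Let $e\in\bar{\mathcal O}$ and $x=\exp e$. Up to nonzero constants independent of $e$,
$$\det(1-xy\mid V)=\delta^2,\qquad\det(\zeta-xy\mid V)=\mathrm{Res}.$$
If $\delta\,\mathrm{Res}\ne0$, the stabilizer of $e$ in $L$ is $Z$, and its stabilizer in $\operatorname{Lie}L$ is zero.

*Proof.* First we show that $D|R_2$ and $-A|R_1$ have the same characteristic polynomial. By density, (ii), and the symmetry between $N_1$ and $N_2$, we may assume that each has distinct eigenvalues. The diagonal block of $e$ on $R_1\otimes R_2$ is $A\otimes1+1\otimes D$. It has rank at most $12$, so its kernel has dimension at least $4$. This forces the two spectra to be opposite.

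Let $j\in\{0,-1\}$ and $\eta=\zeta^j$. Then $\det(\eta-xy)=\det\big((\eta-y)-\eta e\big)$. The operator $\eta-y$ is diagonal, with kernel $V_j$ of dimension $12$. Expand the determinant in principal minors of $e$. As $\operatorname{rank}e\le12$, only the minor of the block $e_{jj}$ on $V_j$ survives.

On $V_0=N_2\otimes E$ this block is $D\otimes1+1\otimes h$, with determinant $\delta^2$. On $V_{-1}$ it is $A'\otimes1+1\otimes D$, with determinant $\pm\mathrm{Res}$. Since $V$ is symplectic, $\det(\zeta-xy)$ and $\det(\zeta^{-1}-xy)$ are proportional. This proves the two formulas.

Now let $\delta\,\mathrm{Res}\ne0$, and let $g\in L$ fix $e$. By (i), its $\mathrm{Spin}(N)$-component acts on $N_1$ by a sign. Since $BB^*=A^2-c$ is invertible, it acts on $N_2$ by the same sign. Hence $g\in Z\cdot\mathrm{SL}(E)$.

Both $V_0$ and $V_{-1}$ map isomorphically onto $V/\ker e$. An element of $\mathrm{SL}(E)$ acts trivially on $V_{-1}$. If it fixes $e$, it therefore acts trivially on $V_0$, so it is trivial. The same argument applies in the Lie algebra. ∎

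### 3.2. A Levelt theorem for $E_7$

Let $C_1$ be the class of root elements and $C_2$ the class of $y$. They have dimensions $34$ and $106$, are defined over $\mathbb F_p$, and are stable under inversion.

At a pair $(x,y)$, the image of the differential of the product map $C_1\times C_2\to G$ is, after translation, the orthogonal complement of $\mathfrak g^x\cap\mathfrak g^y$. By Lemma 3.2, this map is smooth wherever $\delta\,\mathrm{Res}\ne0$.

**Theorem 3.3.** The map $e\mapsto\chi(\exp(e)\,y)$ induces an isomorphism $\bar{\mathcal O}/\!/L\cong G/\!/G$.

*Proof.* We first show that $k[\bar{\mathcal O}]^L=k[f]$.

Take two elements of $\mathcal O^*$ with the same value of $f$ and with $\delta\,\mathrm{Res}\ne0$. By (i), we may assume they have the same $A$. The equation $X^2=c$ gives $BB^*=A^2-c$ and $D=-B^{-1}AB$. So the two matrices $X$ are conjugate under $\mathrm O(N_2)$. By Lemma 3.1(3) the conjugating element has determinant $1$, and by Lemma 3.1(2) the two elements are $L$-conjugate.

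The map $f$ is separable. Indeed, up to signs it is the projection $e\mapsto(A',D,h)\in\operatorname{Lie}L$ followed by characteristic polynomials. The projection is smooth wherever the stabilizer in $\operatorname{Lie}L$ vanishes. It follows that every $L$-invariant is a rational function of $f$.

By (i) and (ii), the image of $f$ misses at most the locus $\delta=c\cdot\operatorname{disc}(A|R_1)=0$, which has codimension two. So the reduced denominator of an invariant must be constant. This proves $k[\bar{\mathcal O}]^L=k[f]$.

Now put $g_i(e)=\chi_i(\exp(e)y)\in k[f]$. The $g_i$ are algebraically independent, because the product map is dominant. On the $i$-th fundamental module, $\exp(te)$ has degree $n_i$ in $t$, where $n_i$ is the $i$-th coefficient of the highest coroot. So $\deg g_i\le n_i$. For $E_7$,
$$(n_1,\dots,n_7)=(2,2,3,4,3,2,1),$$
and these are exactly the numbers (3.1). Hence, for each $n$, the monomials in the $g_i$ of weighted degree at most $n$ are linearly independent elements of $k[f]_{\le n}$, and their number is $\dim k[f]_{\le n}$. Therefore $k[g_1,\dots,g_7]=k[f]$. ∎

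The group $G$ contains $\mathrm{SL}_8/\mu_2$, which acts on $V$ by $\Lambda^2\oplus(\Lambda^2)^*$. On its diagonal torus put
$$P_0=\prod_{i<j}(1-t_it_j),\qquad P_1=\prod_{i<j}\big(1-t_it_j-(t_it_j)^{-1}\big).$$
Then $P_0^2=\det(1-t\mid V)$ and $P_1=\zeta^{-28}\det(\zeta-t\mid V)$. By Lemma 3.2 and Theorem 3.3, $P_0^2$ is a square on $G/\!/G$. So both $P_0$ and $P_1$ are functions on $G/\!/G$, defined over $\mathbb F_p$. Both are irreducible, because their divisors on the torus are reduced and the Weyl group permutes the components transitively.

Let $s$ generate the centre of $\mathrm{SL}_8/\mu_2$. It has order $4$, its centralizer is $\mathrm{SL}_8/\mu_2$, and its eigenvalues on $V$ are $\pm i$. We have
$$P_0(-1)=2^{28},\quad P_1(-1)=3^{28},\qquad P_0(s)=(1-i)^{28}=-2^{14},\quad P_1(s)=1.\tag{3.3}$$

Let $\mathcal U=\{P_0P_1\ne0\}\subset G/\!/G$. From now on $y$ may denote any element of $C_2$. Put
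$$\mathcal Y=\{(x,y)\in C_1\times C_2:\chi(xy)\in\mathcal U\}.$$

**Corollary 3.4.** The map $\mathcal Y\to\mathcal U$ is a $\bar G$-torsor. For $(x,y)\in\mathcal Y$, the product $xy$ is regular, and $\langle x,y\rangle$ lies in no proper parabolic subgroup.

*Proof.* Each fibre of $\bar{\mathcal O}\to\bar{\mathcal O}/\!/L$ contains exactly one closed orbit. Over $\mathcal U$ all stabilizers equal $Z$, so each fibre is a single orbit. Hence $\bar G$ acts simply transitively on the fibres of $\mathcal Y\to\mathcal U$, with trivial infinitesimal stabilizers.

The product map is smooth on $\mathcal Y$, with fibres of dimension $34+106-133=7$. So $\dim C_G(xy)\le7$, and $xy$ is regular. As $\chi$ is smooth at regular elements, $\mathcal Y\to\mathcal U$ is smooth, and hence a torsor.

Suppose $x$ and $y$ lie in a proper parabolic subgroup. Since $y$ is semisimple, this parabolic is defined by a cocharacter $\nu$ commuting with $y$. Put $x_0=\lim_{t\to0}\nu(t)x\nu(t)^{-1}$. Then $\chi(x_0y)=\chi(xy)$, and $\nu$ centralizes both $x_0$ and $y$. This contradicts Lemma 3.2. ∎

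The points $\chi(s)$ and $\chi(-1)$ lie in $\mathcal U(\mathbb F_p)$. By Lang's theorem, the fibres over them have $\mathbb F_p$-points.

### 3.3. Generation

**Proposition 3.5.** If $(x,y)\in\mathcal Y(\mathbb F_p)$ lies over $\chi(s)$, then $H=\langle x,y\rangle$ equals $G(\mathbb F_p)$.

*Proof.* Write $xy=su$ for the Jordan decomposition, replacing $s$ by a conjugate. Then $u$ is regular unipotent in $C_G(s)\cong\mathrm{SL}_8/\mu_2$.

Let $M$ be generated by the $H$-conjugates of the root subgroup containing $x$. It suffices to show that $M=G$. For then the $H$-conjugates of $\log x$ span a $G$-submodule of $\mathfrak g$, and Lemma 2.2 applies.

By (BT) and Corollary 3.4, $M$ is semisimple. Since $H\subseteq M\langle y\rangle$ and $y^6=1$, we have $u\in M$. The element $s$ acts on $M$ with order at most $2$. The component group of $M^s$ is a $2$-group, so $u$ lies in the reductive group $(M^s)^\circ$. By (TZ), this group has type $A_7$, $C_4$ or $A_1$.

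Since $\operatorname{rank}M\le7$, the classification of involutions leaves these possibilities:

| $(M^s)^\circ$ | $M$ |
|---|---|
| $A_7$ | $A_7,\ E_7$ |
| $C_4$ | $C_4,\ A_7,\ E_6$ |
| $A_1$ | $A_1,\ A_1A_1,\ A_2$ |

*Types $A_1$, $A_1A_1$, $A_2$.* Here $u$ is a product of at most two root elements of $M$. Each of these lies in the closure of the $M$-class of some root element of $G$. So $u-1$ has rank at most $24$ on $V$. But $u$ has one Jordan block on $k^8$, so it has $8$ blocks on $k^8\otimes k^8$ and at most $16$ on $V$. Its rank is therefore at least $40$, a contradiction.

*Types $C_4$, $E_6$.* Here $M$ has a trivial composition factor on $V$. For $C_4$ it comes from the symplectic form. For $E_6$, the irreducible modules of dimension at most $56$ have dimension $1$ or $27$. By Clifford's theorem, $M\langle y\rangle$ has a composition factor on which $M$ acts trivially. On it $xy$ acts as $y$. This is impossible, since $xy$ has eigenvalues $\pm i$ and $y^6=1$.

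*Type $A_7$.* Here $Z(M)/Z$ has order $2$, so there is $g\notin Z$ with $gxg^{-1}=x$ and $gyg^{-1}=\pm y$. The elements $y$ and $-y$ are not conjugate, since their fixed spaces on $V$ have dimensions $12$ and $8$. So $g$ centralizes the pair, contradicting Corollary 3.4.

Hence $M=G$. ∎

### 3.4. The double cover

**Proposition 3.6.** If $(x,y)\in\mathcal Y(\mathbb F_p)$ lies over $\chi(s)$, then some $r\in G(\mathbb F_p)$ inverts both $x$ and $y$.

*Proof.* Since $-1$ is in the Weyl group, $(x,y)$ and $(x^{-1},y^{-1})$ always lie in the same fibre of $\mathcal Y\to\mathcal U$. Hence
$$\widetilde{\mathcal Y}=\{(x,y,r)\in\mathcal Y\times G: rxr^{-1}=x^{-1},\ ryr^{-1}=y^{-1}\}$$
is a $\bar G$-equivariant $Z$-torsor over $\mathcal Y$. It descends to a double cover of $\mathcal U$ defined over $\mathbb F_p$.

Since $\operatorname{Pic}\mathcal U=0$, there is a $G$-invariant function $w$ on $\widetilde{\mathcal Y}$, defined over $\mathbb F_p$, with
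$$w(x,y,-r)=-w(x,y,r),\qquad w^2=\kappa P_0^{m_0}P_1^{m_1}.$$
Here $\kappa\in\mathbb F_p^\times$ and $m_0,m_1\in\{0,1\}$. At an $\mathbb F_p$-point $(x,y)$, the element $r$ is rational exactly when $w^2$ is a square in $\mathbb F_p$.

*Step 1: $-\kappa$ is a square.* Take an $\mathbb F_p$-point over $\chi(-1)$. Then $xy=-u$ with $u$ regular unipotent, and $xr$ inverts $u$. So $xr$ lies in the unique Borel subgroup containing $u$, which is defined over $\mathbb F_p$.

Every simple root takes the value $-1$ on the image of $xr$ in the quotient torus. This image is therefore $\pm(2\rho^\vee)(i)$, where $2\rho^\vee$ is the sum of the positive coroots. In $E_7$ we have $(2\rho^\vee)(-1)=-1$. So $r$ is rational exactly when $i\in\mathbb F_p$. By (3.3), $-\kappa$ is a square.

*Step 2: $m_0=1$.* Work over $k$, with $y=\lambda(\zeta)$. Fix $A$ with $\mathrm{Res}\ne0$ and with $a_1^2,a_2^2,a_3^2$ distinct and nonzero. The eigenspaces of $A^2$ are three orthogonal planes in $N_1$. Consider the irreducible curve
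$$\Gamma=\{(c,b_1,b_2,b_3):b_i^2=a_i^2-c,\ cb_1b_2b_3\ne0\}.$$
Map it to $\mathfrak{so}(N)$ by (3.2), with $B$ acting as $b_i$ on the $i$-th plane. For a suitable identification of $N_2$ with $N_1$, all these matrices come from $\mathcal O^*$. Their preimage $\Gamma'\subset\mathcal O^*$ is connected, by Lemma 3.1(2).

Take an inverting element at one point of $\Gamma'$. It commutes with $y^3$, so it lies in a coset $\mathrm{SL}(E)\,r_0$ with $r_0\in\mathrm{Spin}(N)$. The element $r_0$ inverts $y$, so it preserves $N_1$ and $N_2$. It also anticommutes with $X$. It therefore acts on $N$ as $\operatorname{diag}(r_1,-r_1)$, where $r_1$ is a reflection on each of the three planes.

Consequently $r_0$ anticommutes with every $X$ on the curve. By Lemma 3.1(2), each $e\in\Gamma'$ has an inverting element in $\mathrm{SL}(E)\,r_0$. Since $-1\notin\mathrm{SL}(E)$, the double cover splits over $\Gamma'$ into two connected sheets, given by $r\in\mathrm{SL}(E)\,r_0$ and $-r\in\mathrm{SL}(E)\,r_0$.

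Let $n\in\mathrm{Spin}(N_2)\subset L$ be the Clifford product of an orthonormal basis of the first plane in $N_2$. Conjugation by $n$ changes $b_1$ to $-b_1$, so it preserves $\Gamma'$. Since $r_0$ has determinant $-1$ on this plane, $nr_0n^{-1}=y^3r_0$. Comparing actions on $V$ gives $y^3=(-1_G)(-1_E)$. So $n$ exchanges the two sheets.

The function $P_1$ is constant on $\Gamma'$, because $A$ is fixed. If $m_0=0$, then $w$ would take opposite nonzero constant values on the two sheets. This contradicts its invariance under $n$.

*Step 3.* By (3.3), over $\chi(s)$ we have $w^2=-\kappa\cdot2^{14}$. This is a square by Step 1. ∎

### 3.5. Proof of Theorem A

Take $(x,y)\in\mathcal Y(\mathbb F_p)$ over $\chi(s)$, and write $xy=su$. Apply Lemma 2.1 with $\mathcal A=\bar G$ and $\mathcal T$ the fibre over $\chi(s)$. Its hypothesis holds because $y^m=y^{\pm1}$ and $s^m=s^{\pm1}$ for $m$ prime to $6$.

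We obtain $\Phi:\Pi\to\bar G(\mathbb F_p)$. By Proposition 3.5, $\Phi(\Pi^g)=G(\mathbb F_p)/Z=E_7(p)$. It remains to show that $\Phi(\Pi)$ is no larger. By Lemma 2.1(2), it suffices to prove the following.

> If $g\in G$ normalizes $\langle su\rangle$ and $F(g)=\pm g$, then $F(g)=g$.

By Proposition 3.6, the rational element $xr$ inverts $su$. Multiplying $g$ by it if necessary, we may assume that $g\in C=C_G(s)$. Then $gug^{-1}=u^m$ with $p\nmid m$.

So $g$ lies in the unique Borel subgroup of $C$ containing $u$, which is $F$-stable. Let $t$ be the image of $g$ in the quotient torus. Every simple root of $C$ takes the value $m\in\mathbb F_p^\times$ on $t$.

The half-sum $\rho_C^\vee=(\frac72,\frac52,\dots,-\frac72)$ is a cocharacter of $C\cong\mathrm{SL}_8/\mu_2$. It is canonical, so it is defined over $\mathbb F_p$. Thus
$$t\in\rho_C^\vee(m)\,Z(C)=\rho_C^\vee(m)\langle s\rangle.$$
Both factors are fixed by $F$, so $F(t)=t$. Since $-1$ has nontrivial image in this torus, $F(g)=g$. ∎

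## 4. The group $E_6$

### 4.1. Rigidity

Let $G$ be adjoint of type $E_6$, with Borel subgroup $B=TU$ and Weyl group $W$. Write $\operatorname{Aut}G=G\rtimes\langle\tau\rangle$, where $\tau$ is the pinned involution. Its fixed group is $F_4$.

Let $\theta\in G\tau$ be an involution inverting $T$. All elements of $\theta T$ are $T$-conjugate. The $(+1)$- and $(-1)$-eigenspaces of $\theta$ on $\mathfrak g$ have dimensions $36$ and $42$.

Let $C_1$ be the class of $\theta$. Let $C_2$ be the class of $\tau\exp e$, where $e$ is a long root vector of $F_4$; such an $e$ is a root vector of $G$. Both classes have dimension $42=\dim B$.

Each $g\in G\tau$ lies in $U\,n(g)\,U$ for a unique $n(g)$ normalizing $T$. Let $\sigma(g)\in W\tau$ be its action on the root lattice. Thus $B$ is opposite to $gBg^{-1}$ exactly when $\sigma(g)=-1$.

**Lemma 4.1.** For $i=1,2$, the set $C_i\cap B\theta B$ is a single $B$-orbit, and $\sigma(g)^2=1$ for all $g\in C_i$.

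*Proof.* We first show that $C_2$ meets $B\theta B$. For each fundamental coweight $\omega$, the condition $\sigma(g)\omega=-\omega$ is open in $g$. It says that the parabolic $P(\omega)$ is opposite to its $g$-conjugate. As $C_2$ is irreducible, it suffices to satisfy these conditions one at a time.

The $\tau$-fixed roots form a system $D_4$. So $-\tau$ is the product of the reflections in four orthogonal $\tau$-fixed roots $\gamma_1,\gamma_2,\gamma_3,\gamma$. Each $\omega$ is orthogonal to three mutually orthogonal simple roots, and all triples of orthogonal roots in $E_6$ are $W$-conjugate. So some conjugate $\nu$ of $\omega$ is orthogonal to $\gamma_1,\gamma_2,\gamma_3$. Then $\tau s_\gamma\nu=-\nu$.

Choose the sign of $\gamma$ so that $U_\gamma\subset P(\nu)$. For $1\neq u\in U_{-\gamma}$, the element $\tau u\in C_2$ lies in $U_\gamma\,\tau s_\gamma T\,U_\gamma$. It therefore takes $P(\nu)$ to an opposite parabolic, as required.

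Every element of $B\theta B$ is $B$-conjugate into $\theta U$, and its centralizer in $B$ then lies in $T[2]$. So every $B$-orbit in $C_i\cap B\theta B$ is open in $C_i$, and there is only one.

It follows that $B$ has finitely many orbits on $C_2$ [Kn]. The group $\mathbb G_m$ acts on $C_2$, commuting with $G$, by scaling the logarithm of the unipotent part. Being connected, it preserves each $B$-orbit. So each $g\in C_2$ is $B$-conjugate to $g^{-1}$, and $\sigma(g)^2=1$. For $C_1$ this is clear. ∎

For $t\in T$, let $\mathcal T_t$ be the set of pairs $(x,y)\in C_1\times C_2$ such that the semisimple part of $xy$ is $G$-conjugate to $t$.

**Proposition 4.2.** Suppose $\alpha(t)\ne-1$ for all roots $\alpha$. Then $\mathcal T_t$ is a single $G$-orbit. Moreover, let $(x,y)\in\mathcal T_t$, and let $B'$ be any Borel subgroup containing $z=xy$. Then:

1. $B'$ is opposite to $xB'x^{-1}$.
2. $z$ is regular.
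3. If $z=t'u'$ with $t'\in B'\cap xB'x^{-1}$ and $u'\in R_u(B')$, then $u'$ is regular unipotent.

*Proof.* For (1), we may assume that $B'=B$ and, replacing $t$ by a $W$-conjugate, that $z\in tU$. Then $n(x)n(y)=t$, so $\sigma(x)=\sigma(y)=:\sigma$. Suppose $\sigma\ne-1$.

*Reducing the length.* Suppose a simple reflection $s$ satisfies $\ell(s\sigma s)=\ell(\sigma)-2$. Put $\sigma'=s\sigma s$, let $g\in\{x,y\}$, and put $n'=\dot s\,n(g)\,\dot s^{-1}$. Then $g$ is conjugate to an element $g'=n'\cdot\dot su\dot s^{-1}$ with $u\in U$.

Either $\dot su\dot s^{-1}\in U$ and $n(g')=n'$, or $\dot su\dot s^{-1}\in BsB$ and $\sigma(g')=\sigma's$. The second case contradicts Lemma 4.1, because $s$ does not commute with $\sigma'$.

So we may replace $\sigma$ by $\sigma'$ and $t$ by $s(t)$, keeping the relation $n(x)n(y)=t$ with new elements $x\in C_1$, $y\in C_2$. When no further reduction is possible, each simple root made negative by $\sigma$ is sent to its own negative. Let $J$ be the set of these roots. Then $J$ is $\tau$-stable and $\sigma=w_J\tau$, where $w_J$ is the longest element of $W_J$. In particular $x,y\in P_J\langle\tau\rangle$, where $P_J$ is the standard parabolic with Levi subgroup $L_J$.

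*A character.* Let $\alpha$ be a root fixed by $\sigma$. It is orthogonal to $J$, so $L_J\langle\tau\rangle$ acts on the line $\mathfrak g_\alpha$. This defines a character $\psi_\alpha$ of $P_J\langle\tau\rangle$, trivial on $U$, with
$$\alpha(t)=\psi_\alpha(x)\,\psi_\alpha(y).$$

We claim that $\psi_\alpha(y)=1$. The projection of the semisimple part of $y$ to $L_J\langle\tau\rangle$ is conjugate to $\tau$. So it suffices to show that the $(-1)$-eigenspace of $\tau$ contains no root vector. If it did, then by Borel's fixed point theorem it would contain one that is a weight vector for the torus of $F_4$. But such weight vectors are either semisimple or multiples of $e_\beta-\tau e_\beta$ with $\beta\perp\tau\beta$. Neither kind is a root vector.

We claim next that $\psi_\alpha(x)=-1$ for some $\alpha$. The involution $x$ normalizes a maximal torus of $B\cap xBx^{-1}$, so it is $U$-conjugate to $n(x)$. Computing the difference of the dimensions of its two eigenspaces on $\mathfrak g$ gives
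$$-6=\operatorname{tr}\sigma+\sum_{\sigma\alpha=\alpha}\psi_\alpha(x).$$
Since $\sigma\ne-1$, we have $\operatorname{tr}\sigma>-6$, and the claim follows.

Together the two claims give $\alpha(t)=-1$, a contradiction. This proves (1).

*Transitivity.* By (1), any pair in $\mathcal T_t$ is conjugate to one with $x=\theta$ and $y\in\theta tU$. By Lemma 4.1, such $y\in C_2$ exist, and any two are conjugate by some $b\in B$. Both take $B$ to the same opposite Borel subgroup, so $b\in T$. Comparing torus components gives $b^2=1$. So $b$ fixes $\theta$, and $\mathcal T_t$ is one orbit.

*Regularity.* By (1), the projective variety of Borel subgroups containing $z$ embeds in the affine variety $G/T$ of opposite pairs. It is therefore finite, which proves (2).

Taking $t=1$ gives an element $\theta u_0\in C_2$ with $u_0\in U$ regular. For (3), we may assume $B'=B$ and $x=\theta$. Then $\theta t'u'$ is $B$-conjugate to $\theta u_0$, and as above the conjugating element lies in $T$. So $u'$ is $T$-conjugate to $u_0$. ∎

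### 4.2. The choice of $t$

Let $\varepsilon_d$ be the quadratic character of $\mathbb Q(\sqrt{-d})$, and assume that $d$ is invertible in $k$. For $d=1,3,7,11,19$ we choose $t$ of order $4,3,7,11,19$ respectively, satisfying:

> (∗) No root takes the value $-1$ on $t$. The centralizer $C_G(t)$ is connected. The element $t$ is not conjugate to $t^{-1}$. For $m$ prime to the order of $t$, the power $t^m$ is conjugate to $t^{\varepsilon_d(m)}$.

*For $d=1,3$,* take $t=\omega(\xi)$, where $\omega$ is a minuscule coweight and $\xi$ has order $4$ or $3$. The eigenspaces of $t$ on $\mathfrak g$ are the three weight spaces of $\omega$. So $C_G(t)=C_G(\omega)$. Since $\omega$ is not conjugate to $-\omega$, condition (∗) follows.

In the remaining cases the order is prime to $6$, so the first two conditions are automatic.

*For $d=7,11$,* let $\xi$ have order $d$. In the subsystem subgroup $\mathrm{SL}_6$, take respectively
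$$t=\operatorname{diag}(\xi,\xi^2,\xi^4,\xi,\xi^2,\xi^4),\qquad t=\operatorname{diag}(\xi,\xi^3,\xi^4,\xi^5,\xi^9,1).$$
These classes are stable under $t\mapsto t^m$ for $m$ a square modulo $d$. The $27$-dimensional module restricts to $\Lambda^2k^6\oplus(k^6)^*\oplus(k^6)^*$. On it, the multiplicities of $(\xi,\xi^{-1})$ are $(1,8)$ and $(2,3)$ respectively. So $t$ is not conjugate to $t^{-1}$.

*For $d=19$,* take an element of $W$ of order $9$. Its characteristic polynomial is the ninth cyclotomic polynomial, which splits modulo $19$. Let $t$ be an eigenvector in $T[19]$. Then $t$ is conjugate to $t^m$ for all squares $m$. It is not conjugate to $t^{-1}$, because $W$ has no element of order divisible by $18$.

**Proposition 4.3.** Let $t$ be one of these elements, $(x,y)\in\mathcal T_t$, and $H=\langle x,y\rangle$. Then $H$ has trivial centralizer in $\operatorname{Aut}G$, and the $H$-conjugates of the root vector $\log y^2$ span $\mathfrak g$.

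*Proof.* Put $z=xy$ and $H_0=H\cap G=\langle z,y^2\rangle$. Since $z$ is regular and $C_G(t)$ is connected, $C_G(z)$ lies in any Borel subgroup $B'$ containing $z$. The group $C_G(H_0)$ is normalized by $x$, so it lies in the torus $B'\cap xB'x^{-1}$. It then commutes with the regular unipotent element $u'$. Hence
$$C_G(H_0)=1.$$
No outer automorphism centralizes $z$, since it would make $t$ conjugate to $t^{-1}$. This proves the first assertion.

Let $\mathfrak m$ be the span in question, and let $M$ be generated by all root subgroups that stabilize $\mathfrak m$. Then $y^2\in M$, and the stabilizer of $\mathfrak m$ normalizes $M$. By Proposition 4.2(1), $H$ normalizes no proper parabolic subgroup. So $M$ is semisimple, by (BT).

The order of $\operatorname{Out}M$ has no prime factor greater than $3$. Otherwise $M$ would have five factors of type $A_1$. Taking closures of classes as in Proposition 3.5, each would contain opposite root elements of $G$. This would give five commuting root $\mathrm{SL}_2$'s, whereas $E_6$ has at most four mutually orthogonal roots.

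It follows that the unipotent part of $z$ acts on $M$ by an inner automorphism. So does the semisimple part when $d\ge7$. When $d=1,3$, the subspace $\mathfrak m$ is stable under the whole cocharacter through the semisimple part, so the same conclusion holds.

Thus $z=mc$ with $m\in M$ and $c\in C_G(M)$. Then $c$ commutes with $z$ and $y^2$, so $c=1$ and $z\in M$.

Choose a Borel subgroup $B_M$ of $M$ containing $z$, and a Borel subgroup $B'\supseteq B_M$ of $G$. The intersection $B_M\cap xB_Mx^{-1}$ contains a maximal torus of $M$. So both factors of $z=t'u'$ lie in $M$, and $M$ contains a regular unipotent element of $G$.

By (TZ), either $M=G$, or $M$ has type $F_4$ or $A_1$. In the last two cases every semisimple element of $M$ is conjugate to its inverse, contradicting (∗). So $M=G$ and $\mathfrak m=\mathfrak g$. ∎

### 4.3. Proof of Theorem B

By Propositions 4.2 and 4.3, $\operatorname{Aut}G$ acts simply transitively on $\mathcal T=\mathcal T_t\sqcup\mathcal T_{t^{-1}}$. By (∗), this set satisfies the hypothesis of Lemma 2.1.

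Fix $(x,y)\in\mathcal T_t$. The split Frobenius $F_0$ preserves $\mathcal T$, so $F_0(x,y)=a\cdot(x,y)$ for a unique $a\in\operatorname{Aut}G$. The automorphism $a$ is inner exactly when $\varepsilon_d(p)=1$.

The Frobenius $F=a^{-1}F_0$ fixes $x$ and $y$. The simple group $S=O^{p'}(G^F)$ is $E_6(p)$ if $\varepsilon_d(p)=1$, and ${}^2E_6(p)$ otherwise. By Proposition 4.3 and Lemma 2.2, $S\subseteq H$.

The quotient $(\operatorname{Aut}G)^F/S$ is $\mathbb Z/2$ or $S_3$. Its subgroup $H/S$ has even order, so it is self-normalizing. Lemma 2.1 therefore gives $\Phi(\Pi)=\Phi(\Pi^g)=H$. This is a regular $H$-cover of $\mathbb P^1_{\mathbb Q}$.

The quotient of this cover by $S$ is either a double cover branched at $0$ and $1$, or an $S_3$-cover with ramification indices $(2,2,3)$. In both cases it has genus zero. Its reduced fibre over $0$ has degree $1$ or $3$, so it is isomorphic to $\mathbb P^1_{\mathbb Q}$. Hence $S$ is regular over $\mathbb Q$. ∎

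### 4.4. Proof of Theorem D

Take $(x,y)\in\mathcal T_t$ over $\overline{\mathbb Q}$. By Proposition 4.3, $\langle x,y\rangle$ is Zariski dense in $\operatorname{Aut}G$. For almost all $\ell$ it is $\ell$-integral, so it defines a continuous map $\Pi^g\to(\operatorname{Aut}G)(\overline{\mathbb Q}_\ell)$.

The proof of Lemma 2.1, with $m\in\widehat{\mathbb Z}^\times$, extends this map to $\Pi$. The extension is continuous because the orbit map $\operatorname{Aut}G\to\mathcal T$ is an isomorphism of varieties.

The component group defines a double cover branched at $0$ and $1$, which is isomorphic to $\mathbb P^1_{\mathbb Q}$. On an open subset of it we obtain a $G$-local system with Zariski-dense geometric monodromy.

Petrov [Pe, Theorem 2] shows that a geometrically irreducible $\ell$-adic local system on a smooth variety over a number field extends to an integral model, and that its projectivization is de Rham. Apply this to the adjoint local system. Since $G\to\mathrm{PGL}(\mathfrak g)$ is faithful, every rational specialization is unramified almost everywhere and de Rham at $\ell$. By the $\ell$-adic Hilbert irreducibility theorem [Se, §10.6], some rational specialization has the same image as the whole local system. ∎

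## 5. Symplectic groups

We prove Theorem C. Write $2n=6+4q$ (case I) or $2n=8+4q$ (case II), with $q\ge0$. Put $b=1$ in case I and $b=-1$ in case II. Let
$$Y=\mathbb A^1_{\mathbb Q}\smallsetminus\{0,1,b,2,\dots,q+1\}.$$

### 5.1. The local system

Consider three $\mathbb F_p$-local systems on $Y_{\overline{\mathbb Q}}$.

- $\mathcal E$ is the $p$-torsion of the elliptic curve $v^2=u^3+2tu^2+tu$. Its singular fibres at $0,1,\infty$ have types $\mathrm{III},\mathrm I_1,\mathrm I_2^*$. Its geometric monodromy contains two noncommuting transvections, so it is $\mathrm{SL}_2(\mathbb F_p)$.
- $\mathcal Q$ has rank two and monodromy the quaternion group $Q_8\subset\mathrm{SL}_2(\mathbb F_p)$. Its local monodromies at $0,b,\infty$ are $\mathbf i,\mathbf j,(\mathbf{ij})^{-1}$.
- $\mathcal L$ is the quadratic character of $\prod_{j=2}^{q+1}(t-j)$.

Put $\mathcal W=\mathcal E\otimes\mathcal Q\otimes\mathcal L$. It is absolutely irreducible, because $\mathrm{SL}_2(\mathbb F_p)$ is perfect and $\mathcal Q\otimes\mathcal L$ has solvable monodromy. The Weil pairing and the determinant on $\mathcal Q$ give a symmetric pairing $\mathcal W\otimes\mathcal W\to\mathbb F_p(1)$.

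Let $\mathcal V$ be the middle convolution of $\mathcal W$ with the quadratic character. Its fibre at $a\in Y$ is
$$V=H^1\big(\mathbb P^1_{\overline{\mathbb Q}},\,j_*(\mathcal W\otimes\mathcal K_a)\big),$$
where $\mathcal K_a$ is the quadratic character of $t-a$. Poincaré duality gives a perfect alternating pairing on $V$, with values in $H^2(\mathbb P^1_{\overline{\mathbb Q}},\mathbb F_p(1))=\mathbb F_p$.

We use two standard properties of middle convolution ([Ka]; see [DR, Ha] for finite coefficients). First, $\mathcal V$ is absolutely irreducible. Second, at each finite singular point, inertia acts on $\mathcal V/\mathcal V^I$ as it does on $\mathcal W/\mathcal W^I$, twisted by the quadratic character.

At $\infty$ the eigenvalues of $\mathcal W$ are $\pm i$. So $\dim V$ is the sum of the numbers $\dim\mathcal W/\mathcal W^I$ over the finite points. The local monodromies $g$ of $\mathcal V$ are as follows.

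| Point | Rank of $g-1$ | Description |
|---|---|---|
| $0$ | $2$ | $(g-1)^2=0$ |
| $2,\dots,q+1$ | $4$ | $(g-1)^2=0$ |
| $b$ | $4$ | eigenvalues other than $1$ are $i,i,-i,-i$ |
| $1$ (case II) | $2$ | eigenvalues other than $1$ are $-1,-1$ |

All Jordan blocks have size at most $2$. Thus $\dim V=2n$, and these elements generate the geometric monodromy group $H\subseteq\mathrm{Sp}_{2n}(\mathbb F_p)$.

### 5.2. The geometric monodromy

**Lemma 5.1.** $H=\mathrm{Sp}_{2n}(\mathbb F_p)$.

*Proof.* Extend scalars to $k$.

*$H$ is primitive.* Suppose $H$ permutes $m>1$ summands of dimension $d$ transitively. No generator has a cycle of length divisible by $p$, because its Jordan blocks are too small. So the unipotent generators fix every summand, and $d\ge2$.

A cycle of length $e>1$ contributes $d$ full cosets of $\mu_e$ to the eigenvalues. By the table, a generator that moves a summand must act as a single transposition, and $d=2$. There is at most one such generator in case I, and there are at most two in case II. Hence $2n\le4$ or $2n\le6$ respectively, a contradiction.

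*A normal subgroup.* Let $H_1$ be the normal closure of the generator $g_0$ at $0$. By primitivity and Clifford's theorem, $V=V_1\otimes V_2$, where $H_1$ acts irreducibly on $V_1$ and trivially on $V_2$. Since $g_0-1$ has rank $2$, we have $\dim V_2\le2$.

If $\dim V_2=2$, then $g_0$ is a transvection on the self-dual module $V_1$. So $V_1$ is symplectic and $V_2$ is orthogonal. The two isotropic lines of $V_2$ then contradict primitivity. Hence $H_1$ is absolutely irreducible.

*Identification.* We apply the classification of quadratic pairs for $p\ge5$ (Thompson [Th]; see also [Ti], and [PS] for the modules). It says that an irreducible finite linear group generated by elements with $(g-1)^2=0$ is a central product of quasisimple groups of Lie type in characteristic $p$. The module is a tensor product of quadratic modules for the factors.

A quadratic element lies in one factor, so $H$ permutes the factors of $H_1$ transitively. Since $g_0-1$ has rank $2$ and $\dim V>4$, there is only one factor.

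In the list of [PS], the modules admitting a quadratic element of rank at most $2$ are, up to automorphisms, the natural modules of the classical groups, the spin module of $B_3$, and the $7$-dimensional module of $G_2$. The only symplectic ones are the natural modules of symplectic groups. So $H_1=\mathrm{Sp}_{2n}(\mathbb F_p)$. ∎

### 5.3. Descent to $\mathbb Q$

The group $Q_8/\{\pm1\}$ acts simply transitively on the four pairs $(\pm\mathbf i,\pm\mathbf j)$. By Lemma 2.1, the projectivization of $\mathcal Q$ extends to a homomorphism $\pi_1(Y)\to Q_8/\{\pm1\}$.

Pull back $Q_8$ along this homomorphism. In the resulting group, the graph of the geometric monodromy of $\mathcal Q$ is a normal subgroup. The quotient $\mathcal G$ is a central extension of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ by $\{\pm1\}$. In other words, $\mathcal Q$ is a $\mathcal G$-equivariant sheaf on $Y_{\overline{\mathbb Q}}$. The action preserves the determinant pairing, and the central element acts by $-1$.

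The sheaves $\mathcal E$ and $\mathcal L$, and the family $\mathcal K_a$, are defined over $\mathbb Q$. So $\mathcal V$ is $\mathcal G$-equivariant, with the central element acting by $-1$. Its alternating pairing is equivariant and takes values in the trivial module $\mathbb F_p$. We obtain
$$\pi_1(Y)\times_{\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)}\mathcal G\longrightarrow\mathrm{Sp}_{2n}(\mathbb F_p),$$
and hence a homomorphism $\pi_1(Y)\to\mathrm{PSp}_{2n}(p)$. By Lemma 5.1 it is already surjective on the geometric fundamental group. This proves Theorem C. ∎
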